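# Shear forces chaos: power-law lower bounds for Lyapunov exponents without projective hypoellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak additive noise turns shear into chaos in any dimension, with no knowledge of the unperturbed dynamics beyond two bracket identities and a conserved energy. Every hypoelliptic quadratic system that conserves energy and volume and has no linear conservation law has top Lyapunov exponent $\lambda_1\ge c\varepsilon^{1-\kappa}$ at small damping $\varepsilon$, with $\kappa>0$. This includes the Galerkin truncations of the three-dimensional Navier–Stokes equations. We also prove chaos for Langevin dynamics with any number of degrees of freedom, at high temperature for superquadratic polynomial potentials and at low friction for generic potentials. In the latter case we obtain the optimal rate $\varepsilon^{1/3}$.

## 1. Introduction and results

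Consider the equation on $\mathbb R^n$, $n\ge2$,

$$dx_t=F(x_t)\,dt+\sqrt\varepsilon\sum_{k=1}^r\sigma_k\,dW^k_t, \tag{1}$$

where $F$ is smooth and the $\sigma_k$ are constant vectors. Typically $F=X+\varepsilon Y$, with $X$ conservative and $Y$ dissipative. The problem of shear-induced chaos is to show that shear in the flow of $X$ makes the top Lyapunov exponent $\lambda_1$ positive.

### 1.1 Previous results

**Two dimensions.** Chemnitz and Engel [8] proved that $\lambda_1>0$ occurs for the Hopf normal form with additive noise. Baxendale [1] showed that $\lambda_1\sim Cb^{2/3}$ as the shear $b$ tends to infinity. After a time change this reads $\lambda_1\sim C\varepsilon^{1/3}$ with $\varepsilon=1/b$. Building on [4], he proved the same law for the single-well Duffing oscillator [2]. Lam and Kurchan [10] predicted it, non-rigorously, for integrable systems with several degrees of freedom.

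**Higher dimensions.** Bedrossian, Blumenthal and Punshon-Smith [5] proved that $\lambda_1/\varepsilon\to\infty$ for the quadratic systems (3) below, with $\eta=0$. Their theorem gives no rate. It also requires a uniform Hörmander condition for the *projective* process on $\mathbb R^n\times S^{n-1}$. That condition was verified for Lorenz 96 with $n\ge7$ in [5]. It was verified by a computer-assisted proof for two-dimensional Galerkin Navier–Stokes with cutoff $N\ge392$ in [6]. The dichotomy of Bedrossian and Wu [7] also assumes projective hypoellipticity.

The papers [5, 6] leave open a rate $\lambda_1\gtrsim\varepsilon^{1-\kappa}$, the three-dimensional Galerkin equations, many-particle systems, and integrable systems. We obtain results on all four, and never use projective hypoellipticity.

### 1.2 The general theorem

Call a probability measure $\mu$ *admissible* for (1) if:

- solutions of (1) do not explode;
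- $\mu$ is stationary, ergodic and absolutely continuous;
- $\int(|x|^2+\|DF\|)\,d\mu<\infty$.

Let $\dot G_t=DF(x_t)G_t$, $G_0=\mathrm{Id}$, be the linearization. Its Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_n$ sum to $\int\operatorname{div}F\,d\mu$, so

$$(n-1)\lambda_1\ge-\lambda_n+\int\operatorname{div}F\,d\mu. \tag{2}$$

Write $[V,W]=DW\,V-DV\,W$ and $\partial_k=\sigma_k\cdot\nabla_x$. We impose three hypotheses on a smooth vector field $X$.

- **(H1) Energy.** There is a smooth function $H$ with compact sublevel sets and $XH=0$.
- **(H2) Shear.** There are smooth vector fields $U,Z$ with $[X,U]=0$ and $[X,Z]=U$.
- **(H3) Spanning.** For some $\ell\ge1$, the brackets $[V_1,[V_2,\dots,[V_j,U]\dots]]$ with $0\le j\le \ell$ and $V_i\in\{X,\sigma_1,\dots,\sigma_r\}$ span $\mathbb R^n$ at every point.

Hypothesis (H2) says that the flow of $X$ carries $Z$ to $Z-tU$. If $X$ is homogeneous of degree $N\ne1$, it holds with $U=X$ and $Z=-x/(N-1)$. Hypothesis (H3) concerns only vector fields on $\mathbb R^n$.

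**Theorem 1.** *Assume (H1)–(H3) and put $\kappa=2(1+3^\ell)^{-2}$. For every $E$ there are $c,\delta_0>0$ with the following property. Let $0<\varepsilon\le\delta\le\delta_0$, let $\|F-X\|_{C^1(\{H\le E+1\})}\le\delta$, and let $\mu$ be admissible for (1) with $\mu(H\le E)\ge\frac12$. Then*

$$(n-1)\lambda_1\ \ge\ c\,\varepsilon\,\delta^{-\kappa}+\int\operatorname{div}F\,d\mu .$$

### 1.3 Fluid models

Let $B:\mathbb R^n\times\mathbb R^n\to\mathbb R^n$ be symmetric and bilinear. Suppose that $X(x)=B(x,x)$ satisfies $x\cdot X=0$ and $\operatorname{div}X=0$. Let $A$ be symmetric positive definite, and let $L$ be skew-symmetric (a Coriolis term, for example). Consider

$$dx=\big(B(x,x)+\eta Lx-\varepsilon Ax\big)dt+\sqrt\varepsilon\sum_k\sigma_k\,dW^k. \tag{3}$$

**Theorem 2.** *Assume that*

*(a) the Lie algebra generated by $X,\sigma_1,\dots,\sigma_r$ contains all constant vector fields;*

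*(b) the vectors $B(x,x)$ span $\mathbb R^n$, that is, $X$ has no nonzero linear first integral.*

*Then (3) has a unique stationary measure. There are $c,\kappa>0$ such that $\lambda_1\ge c\,\varepsilon(\varepsilon+\eta)^{-\kappa}$ for all small $\varepsilon>0$ and $\eta\ge0$. In particular, for $\eta=0$,*

$$\lambda_1\ge c\,\varepsilon^{1-\kappa}.$$

*If the $\sigma_k$ span $\mathbb R^n$, one can take $\kappa=2/9$ in every dimension.*

By homogeneity, (a) is the ordinary Hörmander condition for the undamped equation. Condition (b) cannot be dropped. For $X=(0,-x_1x_3,x_1x_2)$, $A=\mathrm{Id}$ and $\eta=0$, the linearization is block triangular and all exponents equal $-\varepsilon$.

**Corollary 3.** *Theorem 2 applies to the following systems.*

1. *The Navier–Stokes equations on $\mathbb T^2$ or $\mathbb T^3$, truncated to the frequencies $0<|k|_\infty\le N$ with $N\ge2$, or $0<|k|\le N$ with $N\ge3$. Any forcing satisfying (a) is allowed, and it suffices to force the modes with $|k|^2\le2$.*
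2. *Lorenz 96 with $n\ge4$ and two adjacent coordinates forced.*
3. *The Sabra shell model with at least four shells and the first two shells forced.*

### 1.4 Particle systems and the sharp rate

The Langevin equation on $\mathbb R^d\times\mathbb R^d$ is

$$dq=p\,dt,\qquad dp=-\nabla V(q)\,dt-\gamma p\,dt+\sqrt{2\gamma T}\,dW. \tag{4}$$

We assume that $V$ is smooth, $V\to\infty$ at infinity, and $\int(1+|q|^2+\|D^2V\|)e^{-V/T}dq<\infty$. It is standard that the Gibbs measure is then admissible.

**Theorem 4.** *Let $V$ be a polynomial of degree $N\ge4$ whose top-degree part is positive away from $0$. For every $\gamma_0$ there are $c,T_0>0$ such that $\lambda_1\ge c\,\gamma\, T^{\kappa/N}$ whenever $T\ge T_0$ and $0<\gamma\le\gamma_0$. Here $\kappa>0$ depends only on $N$.*

This covers $\phi^4$ lattices and Fermi–Pasta–Ulam–Tsingou chains with fixed ends and positive quartic coupling, of any size.

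Invariant tori give a stronger bound, even if they form only a Cantor family. Let $n=2d$, and let $(\theta,I)\in\mathbb T^d\times\Omega$ be smooth coordinates on an open subset of $\mathbb R^{2d}$. Let $\omega:\Omega\to\mathbb R^d$ be smooth and let $\mathcal C\subset\Omega$ be compact. Put $X_0=\omega(I)\cdot\partial_\theta$ and $K=\mathbb T^d\times\mathcal C$.

**Theorem 5.** *Let $F=X+\varepsilon Y$, where $X,Y$ are fixed and $\operatorname{div}X=0$. Let $\mu_\varepsilon$ be admissible, with $\int\operatorname{div}Y\,d\mu_\varepsilon$ bounded below. Assume:*

- **(T1)** *$X-X_0$ vanishes with all its derivatives on $K$, and $\det D\omega\ne0$ on $\mathcal C$.*
- **(T2)** *For every $\beta\in\mathbb R^d\setminus\{0\}$ and every orbit of $X_0$ in $K$, some function $\beta\cdot\partial_kI$ is nonconstant along that orbit.*
- **(T3)** *$\liminf_{\varepsilon\to0}\mu_\varepsilon(K)>0$.*

*Then $\lambda_1\ge c\,\varepsilon^{1/3}$ for some $c>0$ and all small $\varepsilon$.*

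Say that $X$ has a *KAM family* if there are coordinates as above such that $\mathcal C$ has positive Lebesgue measure, $X=X_0$ on $K$, and $\det D\omega\neq0$ on $\mathcal C$.

**Corollary 6.** *If $X=(p,-\nabla V)$ has a KAM family, then for each fixed $T$ the equation (4) has $\lambda_1\ge c\,\gamma^{1/3}$ for all small $\gamma$.*

Pöschel's smooth KAM theorem [14] provides a KAM family near any nondegenerate local minimum of $V$ with the following two properties:

- the frequencies $\omega_0$ satisfy $k\cdot\omega_0\ne0$ for $k\in\mathbb Z^d$, $0<|k|_1\le4$;
- the fourth-order Birkhoff normal form $\omega_0\cdot I+\frac12I\cdot QI$ has $\det Q\ne0$.

This is an open and dense condition on the 4-jet of $V$ at the minimum. So Langevin dynamics is generically chaotic at low friction in every dimension, even among uniformly convex potentials.

The exponent $1/3$ in Theorem 5 is optimal in every dimension, by the following extension of the growth rate in [1] to networks.

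**Corollary 7.** *Let $L$ be any real-linear map of $\mathbb C^d$, let $a_j,\sigma>0$, and let $W_j$ be independent planar Brownian motions. The system*

$$dz_j=\big((Lz)_j-(a_j-ib)|z_j|^2z_j\big)dt+\sigma\,dW_j,\qquad 1\le j\le d,$$

*satisfies $c\,b^{2/3}\le\lambda_1\le C\,b^{2/3}$ for all large $b$.*

We do not claim that $\kappa$ is optimal in Theorems 1, 2 and 4. The constants depend on the dimension, so nothing is claimed for the untruncated Navier–Stokes equations.

### 1.5 The idea

We follow covectors $\xi$ instead of tangent vectors. By (H2), the ratio $(\xi\cdot Z)/(\xi\cdot U)$ increases at exactly unit speed along the conservative flow. A stationary law can therefore exist only if it concentrates near the hypersurface $\xi\cdot U=0$. Concentration costs Fisher information, and Fisher information is bounded by the Lyapunov exponents.

Thus we need to control the small values of one function, $\xi\cdot U$, and no regularity in other directions is needed. The derivatives of this function are computed by Lie brackets on $\mathbb R^n$.

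The link with Fisher information and the use of scaling as a source of shear come from [5]. The new ingredients are the monotone ratio on covectors and the estimates built on it.

## 2. A Fisher information inequality

Let $M=\mathbb R^n\times S^{n-1}$. The cotangent lift of a vector field $V$ is

$$\widetilde V(x,\xi)=\big(V(x),\ -DV(x)^{T}\xi+(\xi\cdot DV(x)\xi)\,\xi\big).$$

For a matrix $P$, the field $P\xi-(\xi\cdot P\xi)\xi$ on the sphere has divergence $\operatorname{tr}P-n\,\xi\cdot P\xi$. Hence $\operatorname{div}\widetilde V=n\,\xi\cdot DV\xi$.

Put $\xi_t=G_t^{-T}\xi_0/|G_t^{-T}\xi_0|$. Then $w_t=(x_t,\xi_t)$ is a diffusion with generator $\mathcal L=\widetilde F+\frac\varepsilon2\sum_k\partial_k^2$, and

$$-\int_0^t\operatorname{div}\widetilde F(w_s)\,ds=n\log|G_t^{-T}\xi_0|\le n\log\|G_t^{-1}\|. \tag{5}$$

The next lemma is a weak form of the Fisher information identity of [5], which descends from the entropy inequalities of [3, 9, 11]. Our proof requires neither uniqueness of the lifted stationary measure nor a density for it.

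**Lemma 8.** *Let $\mu$ be admissible. Then $\lambda_n\le0$, and there is a probability measure $\nu$ on $M$ with $x$-marginal $\mu$ such that, for all $\varphi\in C_c^\infty(M)$ and all $k$,*

$$\int\mathcal L\varphi\,d\nu=0,\qquad \Big(\int\partial_k\varphi\,d\nu\Big)^2\le\frac{2n|\lambda_n|}{\varepsilon}\int\varphi^2\,d\nu .$$

*Proof.* Condition $\mu$ on a set of positive measure on which its density is bounded. Give $x_0$ this law, and take $\xi_0$ independent and uniform. Then $w_0$ has a bounded density $f_0$, and $\operatorname{Law}(x_t)\le C\mu$ for all $t$.

The averages $\nu_t=t^{-1}\int_0^t\operatorname{Law}(w_s)\,ds$ are therefore tight. Let $\nu$ be a limit along a sequence $t\to\infty$. Itô's formula gives $\int\mathcal L\varphi\,d\nu=0$. The ergodic theorem shows that the $x$-marginal of $\nu$ is $\mu$.

Fix $k$ and $\varphi$, and consider the equation on $M$ with the same noise and with drift $\widetilde F+\varepsilon\varphi\,\partial_k$. Subtracting the noise path turns it into an ordinary differential equation. So, for each noise path, its solution map $w\mapsto\hat w_t$ is an injective local diffeomorphism on its open domain of definition. By Liouville's formula, its Jacobian is

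$$\exp\int_0^t(\operatorname{div}\widetilde F+\varepsilon\partial_k\varphi)(\hat w_s)\,ds.$$

Let $f_1$ be the probability density on $M$ proportional to $e^{-|x|^2}$. A change of variables gives

$$\int f_1(\hat w_t)\exp\Big(\int_0^t(\operatorname{div}\widetilde F+\varepsilon\partial_k\varphi)(\hat w_s)\,ds\Big)\,dw\le1.$$

Insert the factor $f_0(w)/\sup f_0\le1$ and take expectations. Since $\varphi$ is bounded, Girsanov's theorem converts the result into a statement about the original process:

$$\mathbb E\Big[f_1(w_t)\exp\Big(\int_0^t\big(\operatorname{div}\widetilde F+\varepsilon\partial_k\varphi-\tfrac\varepsilon2\varphi^2\big)(w_s)\,ds+\sqrt\varepsilon\int_0^t\varphi(w_s)\,dW^k_s\Big)\Big]\le\sup f_0 .$$

Apply Jensen's inequality, (5), and the bound $\mathbb E|x_t|^2\le C$. This gives

$$\varepsilon\int\big(\partial_k\varphi-\tfrac12\varphi^2\big)\,d\nu_t\le\frac Ct+\frac nt\,\mathbb E\log\|G_t^{-1}\| .$$

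The right side tends to $-n\lambda_n$, by the $L^1$ convergence in Kingman's theorem. Hence $\varepsilon\int(\partial_k\varphi-\frac12\varphi^2)\,d\nu\le-n\lambda_n$. Taking $\varphi=0$ shows that $\lambda_n\le0$. Optimizing over real multiples of $\varphi$ gives the stated inequality. ∎

From now on, put

$$J=\big(1+2n|\lambda_n|/\varepsilon\big)^{1/2}.$$

By (2),

$$(n-1)\lambda_1\ge\frac{\varepsilon(J^2-1)}{2n}+\int\operatorname{div}F\,d\mu, \tag{6}$$

so it suffices to bound $J$ from below.

We use two consequences of Lemma 8. Suppose that $\varphi$ is supported over a fixed compact set on which $\|F-X\|_{C^1}\le\delta$, and that $\varepsilon\le\delta$. Then

$$\Big|\int\partial_k\varphi\,d\nu\Big|\le J\|\varphi\|_\infty, \tag{F}$$

$$\Big|\int\widetilde X\varphi\,d\nu\Big|\le C\delta J\|\nabla\varphi\|_\infty . \tag{I}$$

Inequality (F) is immediate. For (I), write $\widetilde X=\mathcal L-(\widetilde F-\widetilde X)-\frac\varepsilon2\sum\partial_k^2$ and apply (F) to $\partial_k\varphi$.

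Finally, for a vector field $V$ put $h_V(x,\xi)=\xi\cdot V(x)$, and put $g=\xi\cdot DX\,\xi$. Direct differentiation gives

$$\widetilde Xh_V=h_{[X,V]}+g\,h_V,\qquad \partial_kh_V=h_{[\sigma_k,V]}. \tag{7}$$

## 3. Proof of Theorem 1

Let $\chi$ be a smooth function of $H$ with values in $[0,1]$, equal to $1$ on $\{H\le E\}$ and supported in $\{H\le E+1\}$. Then $\widetilde X\chi=0$. The measure $m=\chi\nu$ has total mass between $\frac12$ and $1$.

Put $a=h_U$ and $b=h_Z$. By (7) and (H2),

$$\widetilde Xa=ga,\qquad\widetilde Xb=a+gb,\qquad\text{so}\qquad \widetilde X(b/a)=1\ \text{ where }a\ne0. \tag{8}$$

Constants below are independent of $F,\mu,\varepsilon,\delta$ and of the parameters $s,t$.

### Step 1. Shear forces concentration

We claim that, for $0<t\le s\le1$,

$$s\,m(|a|>s)\le C\,m(|a|\le t)+C\delta J/t. \tag{9}$$

Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. Take

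$$\varphi=\chi\,\zeta(a/t)\arctan(sb/a).$$

This function is smooth. Since $|a|\ge t/2$ on its support, $\|\nabla\varphi\|_\infty\le C/t$. By (8),

$$\widetilde X\varphi=\chi\,\zeta(a/t)\frac{s\,a^2}{a^2+s^2b^2}+\chi\, g\,\frac at\,\zeta'(a/t)\arctan(sb/a).$$

The first term is nonnegative. It is at least $cs\chi$ where $|a|>s$, because $b$ is bounded over $\operatorname{supp}\chi$. The second term has modulus at most $C\chi\mathbf 1_{\{|a|\le t\}}$. Now (I) gives (9).

### Step 2. A function is rarely much smaller than its derivative

Let $P$ be a fixed smooth function on $M$, and let $\mathcal D\in\{\widetilde X,\partial_1,\dots,\partial_r\}$. We claim that, for $0<t\le1$,

$$m\big(|P|\le t^3,\ |\mathcal DP|>t\big)\le C_PJ\,(t+\delta/t). \tag{10}$$

Put $Q=\mathcal DP$ and take

$$\varphi=\chi\,t^3\arctan(P/t^3)\,\frac{Q}{Q^2+t^2}.$$

The function $y/(y^2+t^2)$ is bounded by $1/t$, and its derivative is bounded by $1/t^2$. Hence $\|\varphi\|_\infty\le Ct^2$, $\|\nabla\varphi\|_\infty\le C/t$, and

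$$\mathcal D\varphi=\chi\,\frac1{1+P^2/t^6}\,\frac{Q^2}{Q^2+t^2}+O(t).$$

The main term is nonnegative, and it is at least $\chi/4$ on the set in (10). Apply (F) if $\mathcal D=\partial_k$, and (I) if $\mathcal D=\widetilde X$. This proves (10).

### Step 3. Concentration costs Fisher information

We iterate (10), as one does with Norris's lemma [12]. Let $\alpha=3^{-\ell}$. We claim that, for $0<t\le1$,

$$m(|a|\le t)\le CJ\,(t^\alpha+\delta/t). \tag{11}$$

By (7), a derivative $\mathcal D_1\cdots\mathcal D_ja$ equals $h_{[V_1,\dots,[V_j,U]\dots]}$ plus a combination, with smooth coefficients, of the functions $h_V$ for shorter brackets $V$ of the same type. Given $(x,\xi)$, choose a shortest such bracket that is not annihilated by $\xi$. One exists with $j\le\ell$ by (H3), and the corresponding derivative of $a$ is nonzero at $(x,\xi)$. By compactness there is $c_0>0$ such that, at every point over $\operatorname{supp}\chi$, some such derivative of order $0\le j\le\ell$ has modulus greater than $c_0$.

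If $t^\alpha>c_0$, then (11) is trivial. Otherwise put $t_j=t^{3^{-j}}$ for $0\le j\le\ell$. Then $t_{j-1}=t_j^3$ and $t\le t_j\le t^\alpha\le c_0$.

Consider a point over $\operatorname{supp}\chi$ where $|a|\le t=t_0$. Choose the least $j$ for which some derivative satisfies $|\mathcal D_1\cdots\mathcal D_ja|>t_j$ there. Then $1\le j\le\ell$. By minimality, the function $P=\mathcal D_2\cdots\mathcal D_ja$ satisfies

$$|P|\le t_j^3,\qquad|\mathcal D_1P|>t_j$$

at that point. So $\{|a|\le t\}$ is covered, over $\operatorname{supp}\chi$, by a fixed finite number of sets of the form in (10). Summing gives (11).

### Step 4. Conclusion

Put $\tau=\alpha/(1+\alpha)$, $t=\delta^{1-\tau}$ and $s=\delta^{\tau(1-\tau)}$. Then $t\le s$, $t^\alpha=\delta/t=\delta^\tau$, and $s^\alpha=\delta^\tau/s=\delta^{\tau^2}$.

By (11) at level $s$,

$$m(|a|\le s)\le CJ\delta^{\tau^2}.$$

By (9), together with (11) at level $t$,

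$$m(|a|>s)\le CJ\delta^\tau/s=CJ\delta^{\tau^2}.$$

Adding these gives $\frac12\le CJ\delta^{\tau^2}$. Therefore $J^2\ge c\,\delta^{-\kappa}$, where $\kappa=2\tau^2=2(1+3^\ell)^{-2}$. For small $\delta_0$, inequality (6) completes the proof. ∎

## 4. Applications of Theorem 1

### Proof of Theorem 2

Let $a_0$ be the least eigenvalue of $A$. Itô's formula gives

$$\mathbb E|x_t|^2\le e^{-2\varepsilon a_0t}|x_0|^2+\frac1{2a_0}\sum_k|\sigma_k|^2 .$$

So solutions do not explode, stationary measures exist, and their second moments are bounded uniformly in $\varepsilon$ and $\eta$.

Every iterated bracket of $X$ and the $\sigma_k$ is homogeneous. By (a), the brackets of degree zero span $\mathbb R^n$. They are unchanged when a linear field is added to $X$, because the additional terms would have negative degree. Thus (3) satisfies the parabolic Hörmander condition. Its semigroup is strong Feller, and its stationary measures are absolutely continuous.

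The noiseless flow converges to $0$, so $0$ lies in the support of every stationary measure. With the strong Feller property, this shows that the stationary measure is unique. It is therefore admissible.

Hypotheses (H1) and (H2) hold with $H=|x|^2$, $U=X$ and $Z=-x$. By the Jacobi identity, the span of the brackets in (H3), over all lengths, is stable under bracketing with the whole Lie algebra. By (a), it contains

$$[u,[v,X]]=2B(u,v) \tag{12}$$

for all constant $u,v$. These vectors span $\mathbb R^n$ by (b), so (H3) holds.

Apply Theorem 1 with $E$ large and $\delta=C(\varepsilon+\eta)$. Since $\operatorname{div}F=-\varepsilon\operatorname{tr}A$, the lower bound follows.

Now suppose that the $\sigma_k$ span $\mathbb R^n$. Then (F) holds, with constant $C_eJ$, for the derivative $\partial_e$ in any fixed direction $e$. By (b), there is a finite smooth partition of unity $\{\rho_e(\xi)\}$ on the sphere, indexed by vectors $e$, with $|\xi\cdot B(e,e)|\ge c$ on $\operatorname{supp}\rho_e$. In the notation of Section 3, take

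$$\varphi=\chi\,\rho_e(\xi)\int_{-\infty}^0(1-\zeta)\Big(\frac{a(x+ue,\xi)}{2t}\Big)\,du .$$

Here $a(x+ue,\xi)$ is quadratic in $u$, with leading coefficient of modulus at least $c$. The integral is therefore $O(\sqrt t)$, and

$$\partial_e\varphi=\chi\rho_e\,(1-\zeta)(a/2t)+O(\sqrt t).$$

Apply (F) and sum over $e$ to get $m(|a|\le t)\le CJ\sqrt t$. Thus (11) holds with $\alpha=\frac12$, and Step 4 gives $\kappa=2/9$. ∎

### Proof of Corollary 3

All three models conserve energy and volume. By (12), the constant fields in the Lie algebra form a subspace closed under $B$. It suffices to show that the forced directions generate $\mathbb R^n$ under $B$, and that the values of $B$ span.

**Navier–Stokes.** We may complexify. Let $\Lambda$ be the set of retained frequencies and put $E_k=\{ue^{ik\cdot x}:u\cdot k=0\}$. If $k,l,k+l\in\Lambda$, then

$$2B(ue^{ik\cdot x},ve^{il\cdot x})=-i\,\Pi_{k+l}\big[(u\cdot l)v+(v\cdot k)u\big]e^{i(k+l)\cdot x},$$

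where $\Pi_{k+l}$ is the projection orthogonal to $k+l$.

Call $(k,l)$ a *good pair* if $k$ and $l$ are not parallel and $|k|\ne|l|$. For a good pair, $B(E_k,E_l)$ spans $E_{k+l}$ (compare [15]). To see this, let $\perp$ denote rotation by a right angle in the plane of $k$ and $l$. For $u=k^\perp$ and $v=l^\perp$, the expression in square brackets is $(k^\perp\cdot l)(l-k)^\perp$. Its inner product with $(k+l)^\perp$ is $(k^\perp\cdot l)(|l|^2-|k|^2)\neq0$. In three dimensions, taking $u=k^\perp$ and $v$ normal to the plane also gives the normal direction.

We now generate every mode from those with $|k|^2\le2$, by induction on $|k|$. Up to signs and permutations of coordinates there are three cases, each using good pairs in $\Lambda$.

- First, $2e_1+e_2=e_1+(e_1+e_2)$, and then $2e_1=(2e_1+e_2)+(-e_2)$.
- For $j\ge3$, we have $je_1=(e_1+e_2)+((j-1)e_1-e_2)$, a sum of shorter vectors.
- If $|k|^2\ge3$, $k_1>0$ and $k$ is not on a coordinate axis, then $k=e_1+(k-e_1)$, a sum of shorter vectors.

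This proves (a) for the stated forcing. Also $e_1=(e_1+e_2)+(-e_2)$ and $e_1+e_2=(2e_1+e_2)+(-e_1)$. So every $k\in\Lambda$ is the sum of a good pair, which proves (b).

**Lorenz 96.** Here $X_j=(x_{j+1}-x_{j-2})x_{j-1}$, with indices modulo $n$. For $n\ge4$ we have $2B(e_j,e_{j+1})=-e_{j+2}$, which gives both (a) and (b).

**Sabra.** On $\mathbb C^N$, with terms outside the range $1,\dots,N$ omitted, the nonlinearity is

$$X_j=i\big(c_1k_{j+1}u_{j+2}\bar u_{j+1}+c_2k_ju_{j+1}\bar u_{j-1}-c_3k_{j-1}u_{j-1}u_{j-2}\big).$$

Here $k_j>0$, and the real coefficients satisfy $c_1+c_2+c_3=0$ and $c_1c_3\ne0$. We have

$$2B(ze_j,we_{j+1})=ic_1k_j\,\bar zw\,e_{j-1}-ic_3k_{j+1}\,zw\,e_{j+2}.$$

Replacing $(z,w)$ by $(iz,-iw)$ changes the sign of the first term only. So shells $j$ and $j+1$ produce both shell $j-1$ and shell $j+2$. For $N\ge4$ this gives (a) and (b). ∎

### Proof of Theorem 4

Let $V_N$ be the top-degree part of $V$. Divide $q$ by $T^{1/N}$, divide $p$ by $T^{1/2}$, and multiply time by $T^{1/2-1/N}$. Equation (4) becomes the Langevin equation with temperature $1$, friction $\varepsilon=\gamma T^{1/N-1/2}$, and potential

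$$T^{-1}V(T^{1/N}q)=V_N(q)+O(T^{-1/N})\quad\text{in }C^2_{\rm loc}.$$

The original exponents are $\gamma/\varepsilon$ times the new ones.

Take $X=(p,-\nabla V_N)$ and $H=\frac12|p|^2+V_N$. Homogeneity gives (H2) with $U=X$ and $Z=-(2q,Np)/(N-2)$.

For (H3), note that $[\partial_{p_i},X]=\partial_{q_i}$. Bracketing $X$ with $N-1$ of the fields $\partial_{q_i}$ gives the constant fields $(0,-\partial_{q_{i_1}}\cdots\partial_{q_{i_{N-1}}}\nabla V_N)$. These span the $p$-directions. Otherwise $e\cdot\nabla V_N\equiv0$ for some $e\ne0$, whereas $e\cdot\nabla V_N(e)=NV_N(e)>0$. By the Jacobi identity, (H3) holds with $\ell=2(N-1)$.

The rescaled Gibbs measures converge as $T\to\infty$, by dominated convergence, so one value of $E$ works for all large $T$. Since $N\ge4$, we have $\varepsilon\le\gamma_0T^{-1/N}$. Apply Theorem 1 with $\delta=CT^{-1/N}$ and $\operatorname{div}F=-\varepsilon d$, and undo the scaling. ∎

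## 5. Proof of Theorem 5

Put $s=\varepsilon^{1/3}$. By (6), it suffices to show that $\liminf_{\varepsilon\to0} sJ>0$. Suppose instead that $sJ\to0$ along a sequence $\varepsilon\to0$. We use (I) with $\delta=C\varepsilon=Cs^3$.

**Test functions.** Put

$$Z_i=\partial_{I_i},\qquad U_i=[X_0,Z_i]=-(\partial_{I_i}\omega)\cdot\partial_\theta .$$

Then $[X_0,U_i]=0$. By (T1), the fields $U_i,Z_i$ form a frame near $K$. The $\mathbb R^d$-valued functions $a=(h_{U_i})$ and $b=(h_{Z_i})$ therefore satisfy $c\le|a|^2+|b|^2\le C$ near $K$.

Choose a smooth cutoff $\chi=\chi_s(I)$ with values in $[0,1]$, equal to $1$ on $\mathcal C$, supported within distance $s$ of $\mathcal C$, and with $|\nabla\chi|\le C/s$. By (T1) and (7), on its support,

$$\widetilde Xa=ga+O(s^3),\qquad \widetilde Xb=a+gb+O(s^3),\qquad\widetilde X\chi=O(s^2).$$

Using the anisotropic scaling of Pinsky and Wihstutz [13], define

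$$R=|a|^2+s^2|b|^2\ge cs^2,\qquad \psi=\frac{s\,a\cdot b}{R},\qquad u=\frac{s^2|b|^2}{R}.$$

Both $\psi$ and $u$ are smooth and homogeneous of degree zero in $(a,sb)$. Hence their gradients are $O(1/s)$, and the terms containing $g$ cancel when we apply $\widetilde X$. Since $\psi^2\le u(1-u)$, we obtain

$$\widetilde X\psi=s(1-u)-2s\psi^2+O(s^2)\ge s(1-3u)-Cs^2, \tag{13}$$

$$\widetilde Xu=2s\psi(1-u)+O(s^2)=O(s). \tag{14}$$

**Mass concentrates on $a=0$.** Apply (I) to $\chi\psi$ and divide by $s$. By (13),

$$\int\chi(1-3u)\,d\nu\le CsJ\to0.$$

By (T3), the masses of the measures $\chi u\,\nu$ are therefore bounded away from zero. Along a subsequence they converge weakly to a nonzero finite measure $m_*$. Since $u\le Cs^2/|a|^2$, the measure $m_*$ is supported in $\{x\in K,\ a=0\}$.

**The limit is invariant.** Let $f$ be a fixed smooth function, and apply (I) to $\chi uf$. By (14),

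$$\Big|\int\chi u\,\widetilde Xf\,d\nu\Big|\le C_f(s+s^2J)\to0.$$

Thus $\int\widetilde Xf\,dm_*=0$ for every $f$. The compact set $K\times S^{n-1}$ is invariant under the flow of $\widetilde X$. Applying the identity to $f$ composed with the flow shows that $m_*$ is invariant, and so is its support.

**The noise is degenerate on the support.** Let $P=h_{X_0}$. Near $K$, the field $X_0$ is a combination of the $U_i$ with smooth coefficients. So $|P|\le C|a|$, and hence $u\le Cs^2/(P^2+s^2)$.

Let $\chi_1\geq0$ be a fixed cutoff, compactly supported in the chart and equal to $1$ near $K$. Apply (F) to $\chi_1\,s\arctan(P/s)\,\partial_kP$. This gives

$$\int\chi_1\frac{s^2}{P^2+s^2}(\partial_kP)^2\,d\nu\le CsJ\to0 .$$

Therefore $\partial_kP=0$ on $\operatorname{supp}m_*$, for every $k$.

**Contradiction.** Take an orbit of $\widetilde X$ in $\operatorname{supp}m_*$. Along it, $a=0$ and $\widetilde Xb=gb$. So $\xi$ is a nonzero multiple of $\beta\cdot dI$ for one fixed $\beta\ne0$. By (7) and $X_0I=0$, the equation $\partial_kP=0$ reads

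$$0=(\beta\cdot dI)\big([\sigma_k,X_0]\big)=-X_0(\beta\cdot\partial_kI).$$

Thus every $\beta\cdot\partial_kI$ is constant along an orbit in $K$. This contradicts (T2). ∎

## 6. Applications of Theorem 5

### Proof of Corollary 6

Here $\varepsilon=\gamma$, $Y=(0,-p)$ and $\sigma_i=\sqrt{2T}\,\partial_{p_i}$.

Since $\omega$ is a local diffeomorphism near $\mathcal C$, the components of $\omega(I)$ are rationally independent for almost every $I\in\mathcal C$. Replace $\mathcal C$ by a compact set of such points that has positive measure. Then replace it by the support of Lebesgue measure restricted to it. Now every orbit in $K$ is dense in its torus, and every full-measure subset of $K$ is dense in $K$.

The gradient of a smooth function vanishes almost everywhere on the zero set of that function. So if a smooth function vanishes on $K$, its gradient vanishes on $K$ too. Iterating gives (T1). The Gibbs measure is independent of $\gamma$ and has positive density, which gives (T3).

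Suppose that (T2) fails. Then for some $\beta\ne0$, the function $f=\beta\cdot I$ has $\nabla_pf$ equal to a constant vector $e$ along an orbit in $K$. By (T1), $df$ solves the adjoint linearized equation along this orbit. In particular $\frac d{dt}\nabla_pf=-\nabla_qf$, so $\nabla_qf=0$. By density, $df=e\cdot dp$ at every point of the torus, and $e\ne0$ because $df\neq0$.

Since $f$ is constant on the torus, so is $e\cdot p$. This constant is the time derivative of the bounded function $e\cdot q$, so it is zero. Hence $e\cdot q$ is also constant on the torus.

The torus is Lagrangian, by a well-known argument of Herman. The restriction of the symplectic form is invariant under a dense linear flow, so it has constant coefficients. It is also exact, so it vanishes.

Two functions that are constant on a Lagrangian submanifold have zero Poisson bracket there. But $\{e\cdot q,e\cdot p\}=|e|^2\ne0$. This contradiction proves (T2), and Theorem 5 applies. ∎

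### Proof of Corollary 7

Rescale time by $b$ and put $\varepsilon=1/b$. The system takes the form (1) with $F=X+\varepsilon Y$, where

$$X_j=i|z_j|^2z_j,\qquad Y_j=(Lz)_j-a_j|z_j|^2z_j.$$

We must show that the rescaled exponent is of exact order $\varepsilon^{1/3}$.

The noise is nondegenerate, and the powers of $|z|^2$ are Lyapunov functions preserved by $X$. So there is a unique stationary measure $\mu_\varepsilon$. It is admissible, and each of its moments is bounded uniformly in $\varepsilon$.

**Lower bound.** In the coordinates $z_j=\sqrt{I_j}\,e^{i\theta_j}$ we have $X=I\cdot\partial_\theta$. Take $\mathcal C=[\rho,1/\rho]^d$ with $0<\rho<1$. Then (T1) holds. If $\beta_j\ne0$, the derivative of $\beta\cdot I$ in the direction of $\operatorname{Re}z_j$ is $2\beta_j\operatorname{Re}z_j$. This is nonconstant along each orbit in $K$, which gives (T2).

For (T3), let $f=(|z_j|^2+t^2)^{1/2}$ with $t>0$. Then $Xf=0$, $|\nabla f|\le1$ and $\Delta f\ge1/f$. Stationarity gives $\int(Yf+\frac{\sigma^2}2\Delta f)\,d\mu_\varepsilon=0$. Letting $t\to0$, we get $\int|z_j|^{-1}d\mu_\varepsilon\le C$. Together with the moment bounds, this gives $\mu_\varepsilon(K)\ge\frac12$ for a small fixed $\rho$. Theorem 5 applies.

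**Upper bound.** Let $v$ be a nonzero solution of the linearized equation. Put $s=\varepsilon^{1/3}$, $y_j=z_j\cdot v_j$ (the real inner product), and $R=|y|^2+s^2|v|^2$.

The linearization of $X$ is $\dot v_j=i|z_j|^2v_j+2iy_jz_j$. Under it and the flow of $X$,

$$\dot y_j=0,\qquad\frac d{dt}|v_j|^2=4y_j\,(iz_j\cdot v_j).$$

Use $|y|\le\sqrt R$ and $|v|\le\sqrt R/s$. The drift of $\log R$ then has three contributions:

- at most $Cs|z|$ from $X$;
- at most $C\varepsilon s^{-1}(1+|z|^3)$ from $\varepsilon Y$;
- at most $C\varepsilon s^{-2}$ from the Itô correction.

Their sum is at most $Cs(1+|z|^3)$. The martingale part of $\log R$ has a bounded integrand, so it is $o(t)$ almost surely. The ergodic theorem gives $\limsup t^{-1}\log R_t\le Cs$. Since $|v|^2\le R/s^2$, we conclude that $\lambda_1\le C\varepsilon^{1/3}$. ∎
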